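\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\av}{\operatorname{Av}}

\begin{document}

\title[Schr\"odinger operators on products of trees]
{Absolutely continuous spectrum of stationary Schr\"odinger
operators on products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Schr\"odinger operator on the product of a regular
tree of large degree $K+1$ with a unimodular transitive graph, for
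instance a second tree, has absolutely continuous spectrum as soon
as the law of the potential is invariant and both the potential and
the transverse hopping have norm $O(\sqrt K)$. No independence,
mixing or regularity of the law is needed, so potentials that are
periodic under an irreducible lattice are included.
\end{abstract}
\maketitle

\section{Introduction}
Let $\T$ be the regular tree of degree $K+1\geq 3$, let $Y$ be a
connected, locally finite graph, and let $X=\T\times Y$ be their
Cartesian product. Fix closed subgroups $G_1\subset\Aut(\T)$ and
$G_2\subset\Aut(Y)$ that are unimodular and transitive on vertices.
The main example is a second regular tree $Y$. In that case $X$ is
the graph of an affine building of rank two, and any two of its
vertices lie in a common copy of $\Z^2$. We write $o$ for a base
point in any of these graphs.

By a stationary potential we mean a random function $V:X\to\R$,
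bounded by a non-random constant $\|V\|$, whose law $\PP$ is
invariant and ergodic under $G_1\times G_2$. We study the operator
\[
H=A_X+V
\]
in $\ell^2(X)$, where $A_X$ is the adjacency operator. Independent,
identically distributed values with any bounded law give a stationary
potential. So does a bounded function that is invariant under a
lattice $\Gamma\subset G_1\times G_2$, after translation by a random
point of $(G_1\times G_2)/\Gamma$. The translates are unitarily
equivalent, and therefore the results below apply to the periodic
operator itself.

Let $\Sigma$ be the set of all $E\in\R$ such that
\[
\lim_{\eta\downarrow0}\im\,
\langle\delta_o,(H-E-i\eta)^{-1}\delta_o\rangle\in(0,\infty)
\]
with positive probability. By ergodicity and Fubini's theorem,
$\Sigma$ is almost surely an essential support of the absolutely
continuous part of $H$. Thus $H$ has absolutely continuous spectrum
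exactly when the Lebesgue measure $|\Sigma|$ is positive. Our
question is whether invariance of the law is enough for this.

\begin{thm}\label{t:main}
There are absolute constants $C_0,c_0>0$ with the following property.
Let $M\geq1$ and $\log K\geq C_0M^2\log(2M)$. Then, for every
stationary potential with $\|A_Y\|+\|V\|\leq M\sqrt K$,
\[
|\Sigma|\geq\frac{c_0\sqrt K}{M^3\log^2(2M)}\,.
\]
In particular, $H$ almost surely has absolutely continuous spectrum.
\end{thm}

Here $M$ may grow with $K$, so the potential may be much larger than
the width of the free spectrum. For weak potentials we can also
locate $\Sigma$. Let $\nu$ be the spectral measure of $A_Y$ at a
vertex, and put
\[
\beta(E)=\frac1K\int(E-s)\sqrt{(4K-(E-s)^2)_+}\;d\nu(s).
\]

\begin{thm}\label{t:weak}
For any $M\geq1$ and $\beta_0>0$ there exist $K_0$ and $c>0$ with the
following property. Let $K\geq K_0$ and $\|A_Y\|\leq M\sqrt K$, and
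let $J$ be a compact interval on which $|\beta|\geq\beta_0$. Then
there is $\lambda_0>0$, independent of $G_1$, $G_2$ and $\PP$, such
that
\[
|\Sigma\cap J|\geq c\,|J|
\]
for every stationary potential with $\|V\|\leq\lambda_0$.
\end{thm}

If $Y$ is the tree of degree $L+1$, then the spectrum of $A_X$ is the
interval $|E|\leq2\sqrt K+2\sqrt L$, and we obtain the following.

\begin{cor}\label{c:trees}
Let $Y$ be the regular tree of degree $L+1$, where $1\leq L\leq K$.

{\rm(a)} For all but finitely many pairs $(K,L)$, every stationary
potential with $\|V\|\leq\sqrt K$ almost surely gives absolutely
continuous spectrum.

{\rm(b)} For any $\delta\in(0,1)$ there exist $K_0$ and $c>0$ such
that, for $K\geq K_0$, the conclusion of Theorem~\ref{t:weak} holds
for every compact interval
\[
J\subset\{E:\ \delta\sqrt K\leq|E|\leq(2-\delta)\sqrt K+2\sqrt L\}.
\]
\end{cor}

This covers periodic operators for the irreducible lattices of Burger
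and Mozes \cite{BM}, when the degree is large. Some of these groups
are simple, so that there are no finite-dimensional Bloch waves other
than the periodic ones. It also covers every ergodic action of a
product of free groups $F_r\times F_s$ with $r\geq s$ and $r$ large.
For these actions all small sampling functions give absolutely
continuous spectrum. For aperiodic actions of $\Z$, in contrast, a
generic continuous sampling function gives none, by a theorem of
Avila and Damanik \cite{AD}.

To prove the theorems, we regard $H$ as an operator on $\T$ whose
potential takes values in a finite von Neumann algebra. An edge of
$\T$ cuts $X$ into two halves, and the coupling between them is
described by the product $g_1g_2$ of their boundary Green operators.
We first show that, on average over the $K+1$ edges at a vertex, this
product is similar to an operator $Q$ for which the trace of
$\log(1+|Q|)$ is $O(1/K)$. This step develops an idea of Aizenman,
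Sims and Warzel \cite{ASW}, who used the Lyapunov exponent and the
concavity of the logarithm to compare neighboring branches of a tree.

Next, $g_1$ and $g_2$ become self-adjoint in the limit at energies
outside $\Sigma$. A scalar Cauchy transform with real boundary values
has a tail of order $1/t$, by the formula of Boole and Loomis
\cite{Lo}. Summed over $\log K$ dyadic scales, such a tail would
contribute $(\log K)/K$, which is too much. A similar logarithm
appears in the theory of resonances on trees \cite{AAT,AW}. In our
case the similarity between $g_1g_2$ and $Q$ has no uniform bound, and
we cannot compare tails directly. Instead we apply Jensen's
inequality to the Fuglede--Kadison determinant of $1+itg_1g_2$, which
is unchanged by similarities, and integrate over $t$.

The method needs a large degree, and the threshold that it gives is
very large. It leaves open the finitely many products excluded in
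Corollary~\ref{c:trees}(a). It does not apply to irreducible buildings
of higher rank, and it does not exclude singular spectrum. Some
hypotheses of the above kind are necessary. Strong independent
disorder gives pure point spectrum \cite{AM}. Arbitrarily weak radial
disorder, whose law is not invariant, destroys the absolutely
continuous spectrum of a tree \cite{ASW}. In Euclidean space of any
dimension, so do certain weak limit-periodic potentials \cite{DFG}.

We now recall the closest earlier results.

On a tree, Klein \cite{Kl} proved that weak independent disorder
leaves intervals of purely absolutely continuous spectrum. In
\cite{ASW} the stability of the absolutely continuous spectrum was
obtained for potentials that are weakly correlated, in the sense that
the joint law on two branches dominates a multiple of the product
law. Aizenman and Warzel \cite{AW} went beyond the perturbative regime
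for independent potentials with a density.

Products of a tree with a finite graph were studied by Froese,
Halasan and Hasler \cite{FHH}, by Klein and Sadel \cite{KS} and by
Shamis \cite{Sh}. Recently, absolutely continuous spectrum was
obtained by Becker and Oltman \cite{BO} on the product of a hyperbolic
square lattice with $\Z^d$, and in \cite{OA} on $\Z^d$ with $d\geq3$.
The proof in \cite{BO} also averages a tunneling amplitude over the
energy by Jensen's formula. All these works assume that the potentials
in different sites, or in different fibers, are independent.

For operators that are only assumed to be invariant, von Neumann
algebras were used by Bordenave, Sen and Vir\'ag \cite{BSV} and by
Bordenave \cite{Bo} to prove continuity properties of the averaged
spectral measure. Such properties do not determine the spectral type.
We know of no earlier theorem that gives absolutely continuous
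spectrum on a product of two trees from invariance alone.

\section{Proof of the main theorems}
Let $\cM$ be the von Neumann algebra of essentially bounded random
operators $b=b(V)$ in $\ell^2(Y)$ that are covariant under $G_2$. Since
$G_2$ is transitive and unimodular,
\[
\tau(b)=\EE\,\langle\delta_o,b\,\delta_o\rangle
\]
is a faithful normal trace on $\cM$ with $\tau(1)=1$ (see
\cite[Section 5]{AL}). For $x\in\T$ put $a_x=A_Y+V(x,\cdot)\in\cM$.
In $\ell^2(\T;\ell^2(Y))$ we then have
\[
(H\psi)(x)=a_x\psi(x)+\sum_{y\sim x}\psi(y).
\]

Let $(x,y)$ be a directed edge of $\T$, and let $\T_{xy}$ be the
component of $y$ after this edge is removed. For $z$ in the upper
half-plane $\C_+$, denote by $g_{xy}(z)\in\cM$ the diagonal block at
$y$ of the resolvent of the restriction of $H$ to $\T_{xy}\times Y$.
It is holomorphic in $z$ and invertible, and the Schur complement
formula gives
\begin{equation}\label{e:rec}
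g_{xy}^{-1}=a_y-z-\sum_{w\sim y,\ w\neq x}g_{yw}.
\end{equation}

The group $G_1$ acts on $\cM$ by trace-preserving automorphisms, and
the family $g_{xy}$ is equivariant. The numbers $f(x,y)$ that we form
from this family by taking traces are therefore $G_1$-invariant. By
the mass transport principle \cite{BLPS}, they satisfy
\begin{equation}\label{e:mtp}
\av f:=\frac1{K+1}\sum_{y\sim o}f(o,y)
=\frac1{K+1}\sum_{y\sim o}f(y,o).
\end{equation}
Put
\[
\Theta(z)=\av\tau\big(g_{yx}(z)g_{xy}(z)\big),\qquad
d\omega_z(E)=\frac1\pi\,\frac{\im z}{|E-z|^2}\,dE.
\]

\begin{thm}\label{t:key}
Let $N\geq2$ and $K\geq N^8$. Suppose that, at some $z_0\in\C_+$,
\begin{equation}\label{e:N}
\|g_{xy}(z_0)\|\leq N/\sqrt K,\qquad
\|g_{xy}(z_0)^{-1}\|\leq N\sqrt K
\end{equation}
for all directed edges. Then
\[
K\,|\im\Theta(z_0)|\leq400\log N
\left(\omega_{z_0}(\Sigma)^{1/2}+\frac1{\log K}\right).
\]
\end{thm}

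We postpone the proof to Section~\ref{s:det} and first derive the
results of the introduction.

\begin{proof}[Proof of Theorem~\ref{t:main}]
The operator $H$ and its restrictions have norm at most $3M\sqrt K$.
Take $R=30M\sqrt K$ and $z_0=Re^{i\pi/4}$. The Neumann series gives
$\|z_0g_{xy}(z_0)+1\|\leq1/9$. Hence (\ref{e:N}) holds with $N=34M$,
and $|z_0^2\Theta(z_0)-1|\leq1/4$. Since $z_0^2=iR^2$, it follows that
\[
K\,|\im\Theta(z_0)|\geq\frac{3K}{4R^2}=\frac1{1200M^2}\,.
\]
If $C_0$ is large enough, then $K\geq N^8$ and $400\log N/\log K$ is
at most half of the last number. Theorem~\ref{t:key} now bounds
$\omega_{z_0}(\Sigma)$ from below by an absolute multiple of
$M^{-4}\log^{-2}(2M)$. The density of $\omega_{z_0}$ is less than
$1/R$, so $|\Sigma|\geq R\,\omega_{z_0}(\Sigma)$, and the theorem
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:weak}]
We may assume that $|J|>0$. A superscript $0$ will refer to $V=0$. We
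have $g^0_{xy}(z)=f(z-A_Y)$, where
\[
f(\zeta)=\frac{-\zeta+\sqrt{\zeta^2-4K}}{2K}
\]
is the Green function of the rooted tree. It is continuous on
$\overline{\C}_+$ and satisfies $|f|\leq K^{-1/2}$ and
$f^{-1}=-\zeta-Kf$. For real $\zeta$,
\[
\im f(\zeta)^2=-\frac{\zeta\sqrt{(4K-\zeta^2)_+}}{2K^2}\,.
\]
Thus $K\im\Theta^0(E+i\varepsilon)\to-\beta(E)/2$ uniformly on $J$ as
$\varepsilon\downarrow0$. Since $\beta\neq0$ on $J$, we have
$|E|\leq3M\sqrt K$ there, and so
$\|g^0_{xy}(E+i\varepsilon)^{-1}\|\leq6M\sqrt K$ for
$\varepsilon\leq1$.

Put $N=7M$ and define $c$ by $400\sqrt{2c}\,\log N=\beta_0/8$. Choose
$K_0\geq N^8$ with $400\log N/\log K_0\leq\beta_0/8$. Given $K\geq K_0$,
$Y$ and $J$, fix $\varepsilon\in(0,1]$ so small that
\[
\min_{E\in J}K\,|\im\Theta^0(E+i\varepsilon)|\geq\frac{\beta_0}3,
\qquad
\int_{\R\setminus J}\omega_{E+i\varepsilon}(J)\,dE\leq c\,|J|.
\]
On the line $\im z=\varepsilon$ the resolvent identity gives
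$\|g_{xy}-g^0_{xy}\|\leq\|V\|/\varepsilon^2$. Hence there is
$\lambda_0>0$ such that, for $\|V\|\leq\lambda_0$ and $E\in J$, the
point $z_0=E+i\varepsilon$ satisfies (\ref{e:N}) and
$K|\im\Theta(z_0)|\geq\beta_0/4$. By Theorem~\ref{t:key},
$\omega_{E+i\varepsilon}(\Sigma)\geq2c$ for all $E\in J$. The Poisson
kernel is symmetric, so
\[
2c\,|J|\leq\int_J\omega_{E+i\varepsilon}(\Sigma)\,dE
=\int_\Sigma\omega_{E+i\varepsilon}(J)\,dE
\leq|\Sigma\cap J|+c\,|J|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:trees}]
Since $\|A_Y\|=2\sqrt L\leq2\sqrt K$, part (a) is Theorem~\ref{t:main}
with $M=3$.

The function $\beta$ is odd. For (b) it is therefore enough to bound
$\beta(E\sqrt K)$ from below by a positive constant, for large $K$ and
$\delta\leq E\leq2-\delta+2\sqrt{L/K}$. By compactness we may consider
a sequence along which $K\to\infty$, $L/K\to\kappa\in[0,1]$ and
$E\to E_*\in(0,2+2\sqrt\kappa)$. If $\kappa=0$, then $\beta(E\sqrt K)$
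tends to $E_*\sqrt{4-E_*^2}>0$. If $\kappa>0$, then the Kesten--McKay
measure $\nu$, rescaled by $\sqrt K$, converges weakly to the
semicircle law on $[-2\sqrt\kappa,2\sqrt\kappa]$. Denoting its density
by $\rho$, we find the limit
\[
\int_0^2s\sqrt{4-s^2}\,\big(\rho(E_*-s)-\rho(E_*+s)\big)\,ds.
\]
The function $\rho$ is even and strictly decreasing on
$[0,2\sqrt\kappa]$. So the integrand is nonnegative, and it is positive
on the nonempty open set of $s\in(0,2)$ with $|E_*-s|<2\sqrt\kappa$.
\end{proof}

\section{Determinant estimates for the coupling across an edge}
\label{s:det}
In this section we prove Theorem~\ref{t:key}. We fix $z_0$ as in its
statement and write $\omega=\omega_{z_0}$. Unless another argument is
shown, all operators are evaluated at $z=E+i\eta$ with $\eta>0$.

\subsection{Determinants and singular values}~\\
For $b\in\cM$ let $\mu_r(b)$, $0<r<1$, be the generalized singular
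values \cite{FK}. We will use the relations
\[
\tau(f(|b|))=\int_0^1f(\mu_r(b))\,dr,\qquad
\mu_{r+r'}(bb')\leq\mu_r(b)\mu_{r'}(b'),
\]
where $f$ is continuous and increasing with $f(0)=0$.

The Fuglede--Kadison determinant \cite{FuK} is given by
$\log\Delta(b)=\tau(\log|b|)\in[-\infty,\infty)$. It is multiplicative,
and it satisfies $\Delta(b^*)=\Delta(b)$ and
$\log\Delta(e^b)=\re\tau(b)$. If $b(z)$ is holomorphic, then
$\log\Delta(b(z))$ is subharmonic \cite{Br,RV}. Put
\[
\varphi(b)=\tau\big(b(1+b^*b)^{-1}\big).
\]

\begin{lem}\label{l:det}
For any $b\in\cM$,
\[
\log\Delta(1+b)\leq\tfrac12\,\tau\log(1+b^*b)+\re\varphi(b).
\]
\end{lem}

\begin{proof}
Let $B=1+b^*b$, so that $|1+b|^2=B+b+b^*$. Applying the inequality
$\log x\leq x-1$ to the positive operator $B^{-1/2}|1+b|^2B^{-1/2}$, we
get
\[
2\log\Delta(1+b)-\log\Delta(B)\leq\tau\big(B^{-1}(b+b^*)\big)
=2\re\varphi(b).\qedhere
\]
\end{proof}

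\subsection{Estimates at all energies}~\\
Define
\[
m_{xy}=\im g_{xy},\qquad
s_{xy}=-\im g_{xy}^{-1}=\eta+\sum_{w\sim y,\ w\neq x}m_{yw},
\]
where the last equality is (\ref{e:rec}). Then
\begin{equation}\label{e:ms}
m_{xy}=g_{xy}^*s_{xy}g_{xy}=g_{xy}s_{xy}g_{xy}^*,
\end{equation}
and both $m_{xy}$ and $s_{xy}$ are positive and invertible. The
operator
\[
Z_{xy}=m_{xy}^{1/2}s_{yx}^{-1/2}
\]
compares one branch at the vertex $x$ with the other $K$ branches.
Put
\begin{align*}
D(z)&=\av\tau\log(1+Z_{xy}^*Z_{xy}),\\
\gamma(z)&=-2\av\log\Delta(g_{xy})-\log K.
\end{align*}

\begin{prop}\label{p:entropy}
We have $\gamma\geq0$ and $D\leq3(1+\gamma)/K$ in $\C_+$. Moreover,
\begin{equation}\label{e:D}
\limsup_{\eta\downarrow0}
\left(\int D(E+i\eta)^2\,d\omega(E)\right)^{1/2}
\leq\frac{24\log N}{K}\,.
\end{equation}
\end{prop}

\begin{proof}
For $1\leq k\leq K+1$, let $f_k$ be the mean of
\[
\log\Delta\Big(\eta+\sum_{y\in I}m_{oy}\Big)
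\]
over all sets $I$ of $k$ neighbors of $o$. For positive invertible $B$
and $m$, the difference
\[
\log\Delta(B+m)-\log\Delta(B)=\tau\log(1+m^{1/2}B^{-1}m^{1/2})
\]
is nonincreasing in $B$. Adding the neighbors in a uniformly random
order, we see that $f_{k+1}-f_k$ is nonincreasing in $k$. The last of
these increments is $f_{K+1}-f_K=D$.

Let $\ell=\av\log\Delta(m_{xy})$. The logarithm is operator monotone
and concave, so $f_k\geq\ell+\log k$. By (\ref{e:ms}) and
(\ref{e:mtp}),
\[
f_K=\frac1{K+1}\sum_{y\sim o}\log\Delta(s_{yo})=\ell+\gamma+\log K.
\]
Taking $k=K$ gives $\gamma\geq0$. Taking $k=\lceil K/2\rceil$ gives
\[
\frac K3\,D\leq(K-k)D\leq f_K-f_k\leq\gamma+\log2.
\]

To prove (\ref{e:D}), consider the holomorphic function
$F=\av\tau(\log g_{xy})$, with the principal logarithm. Then
$\gamma=-2\re F-\log K$. If $\im g$ is positive and invertible, the
formulas
\[
\log g=\int_0^\infty\big((1+u)^{-1}-(g+u)^{-1}\big)\,du,\qquad
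\log(-g^{-1})=i\pi-\log g
\]
show that $0\leq\im\log g\leq\pi$. Hence $0\leq\im F\leq\pi$. Map
$\C_+$ conformally onto the unit disc, with $z_0$ going to $0$. By
Parseval's identity, $F(\cdot+i\eta)$ becomes a function in the Hardy
space $H^2$, and its real and imaginary parts have equal variances on
the boundary. So, with respect to $\omega$, the function
$\gamma(E+i\eta)$ has mean $\gamma(z_0+i\eta)$ and standard deviation
at most $\pi$. Finally, $\gamma(z_0)\leq2\log N$ by (\ref{e:N}), and
$1+\pi+2\log N\leq8\log N$.
\end{proof}

Fix a directed edge $(x,y)$. We replace the subscript $yx$ by $1$ and
the subscript $xy$ by $2$, so that $Z_1=m_1^{1/2}s_2^{-1/2}$ and
$Z_2=m_2^{1/2}s_1^{-1/2}$. By (\ref{e:ms}), the operators
\[
u_j=s_j^{1/2}g_jm_j^{-1/2},\qquad
\tilde u_j=s_j^{1/2}g_j^*m_j^{-1/2}
\]
are unitary, and
\begin{equation}\label{e:uu}
u_j-\tilde u_j=2i\,s_j^{1/2}m_j^{1/2}.
\end{equation}
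Put
\begin{equation}\label{e:Q}
\begin{aligned}
Q&=u_1Z_1u_2Z_2=s_1^{1/2}\,g_1g_2\,s_1^{-1/2},\\
\tilde Q&=\tilde u_1Z_1\tilde u_2Z_2=s_1^{1/2}\,g_1^*g_2^*\,s_1^{-1/2},
\end{aligned}
\end{equation}
and, for $t\geq1$,
\begin{align*}
p_t(z)&=\tfrac14\av\big(\tau\log(1+t^2|Q|^2)
+\tau\log(1+t^2|\tilde Q|^2)\big),\\
q_t(z)&=\tfrac12\av|\varphi(tQ)-\varphi(t\tilde Q)|.
\end{align*}

\begin{prop}\label{p:upper}
For $t\geq1$ and either sign,
\begin{equation}\label{e:upper}
\av\log\Delta(1\pm itg_1g_2)\leq p_t+q_t.
\end{equation}
Moreover,
\begin{equation}\label{e:pq}
\int_1^\infty p_t\,\frac{dt}{t^2}\leq7D,\qquad
q_t\leq\min(1,\,4tD).
\end{equation}
\end{prop}

\begin{proof}
The adjoint of $1\pm itg_1g_2$ is $1\mp itg_2^*g_1^*$, which is similar
to $1\mp itg_1^*g_2^*$. Hence (\ref{e:Q}) gives
\[
\Delta(1\pm itg_1g_2)=\Delta(1\pm itQ)=\Delta(1\mp it\tilde Q).
\]
Apply Lemma~\ref{l:det} to the last two expressions and take the mean
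of the results. The terms with $\varphi$ contribute
$\pm\frac12\re\,i(\varphi(tQ)-\varphi(t\tilde Q))$, and (\ref{e:upper})
follows.

By (\ref{e:Q}), $\mu_{2r}(Q)\leq\mu_r(Z_1)\mu_r(Z_2)$. Since
$(1+ab)^2\leq(1+a^2)(1+b^2)$, this implies
\[
\tau\log(1+|Q|)\leq\tau\log(1+|Z_1|^2)+\tau\log(1+|Z_2|^2).
\]
The same holds for $\tilde Q$. Using (\ref{e:mtp}), we obtain
\begin{equation}\label{e:QD}
\av\tau\log(1+|Q|)\leq2D,\qquad\av\tau\log(1+|\tilde Q|)\leq2D.
\end{equation}
For $\sigma>0$ we have $\min(\sigma,1)\log2\leq\log(1+\sigma)$, and
therefore
\[
\int_1^\infty\log(1+t^2\sigma^2)\,\frac{dt}{t^2}
=\log(1+\sigma^2)+2\sigma\arctan\frac1\sigma\leq7\log(1+\sigma).
\]
With (\ref{e:QD}), this proves the first part of (\ref{e:pq}). For the
second part, the polar decomposition gives
\[
|\varphi(tQ)|\leq\tau\Big(\frac{t|Q|}{1+t^2|Q|^2}\Big)
\leq\min\big(\tfrac12,\ 2t\,\tau\log(1+|Q|)\big).
\]
The same is true of $\tilde Q$, and we use (\ref{e:QD}) again.
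\end{proof}

\subsection{Estimates outside $\Sigma$}~\\
We now show that the term $q_t$ disappears at the energies that carry
no absolutely continuous spectrum.

\begin{prop}\label{p:real}
For every $t\geq1$,
\[
\lim_{\eta\downarrow0}\int_{\R\setminus\Sigma}q_t(E+i\eta)\,d\omega(E)=0.
\]
\end{prop}

\begin{proof}
We work in the algebra
$L^\infty(\R\setminus\Sigma,\omega)\,\bar\otimes\,\cM$ with the finite
trace $\hat\tau=\int_{\R\setminus\Sigma}\tau\,d\omega$. Call a family
$b_\eta$ in this algebra \emph{tight} if
\[
\lim_{R\to\infty}\limsup_{\eta\downarrow0}
\hat\tau\big(1_{[R,\infty)}(|b_\eta|)\big)=0,
\]
and \emph{small} if the upper limit vanishes for every $R>0$. These are
boundedness in measure and convergence to zero in measure. By the
singular value inequalities for sums and products
\cite[Lemma 2.5]{FK}, the tight families form a $*$-algebra in which
the small ones form an ideal. The square root of a small positive
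family is small. A small family that is bounded in norm tends to zero
in $L^1(\hat\tau)$.

First, $g_j$ and $g_j^{-1}$ are tight. Indeed, let $B$ be $g_j$ or
$-g_j^{-1}$, so that $\im B\geq0$. For $\varepsilon>0$, the function
$w=(1-i\varepsilon B)^{-1}$ is holomorphic and $\|w\|\leq1$. We have
$1-w=-i\varepsilon Bw$ and
$ww^*\geq\frac12(1+\varepsilon^2B^*B)^{-1}$. Hence
\[
\tfrac14\,\tau\big(1_{[1/\varepsilon,\infty)}(|B|)\big)
\leq\varepsilon^2\tau(B^*Bww^*)=\tau(|1-w|^2)\leq2\re\tau(1-w).
\]
The right-hand side is a bounded harmonic function. Its integral with
respect to $\omega$ is its value at $z_0+i\eta$, which is at most
$2\varepsilon\|B(z_0+i\eta)\|$. This proves the claim. The operators
$Z_j$ are tight by (\ref{e:D}), and hence so are $Q$ and $\tilde Q$.

Next, let $\mathbf G$ be the $2\times2$ block of $(H-z)^{-1}$ at the
vertices $x,y$, and let $b\geq0$ be a diagonal entry of
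$\im\mathbf G$. Put $b_o=\langle\delta_o,b\,\delta_o\rangle$. By
concavity,
\[
\tau\Big(\frac b{1+b}\Big)\leq\EE\,\frac{b_o}{1+b_o}\,.
\]
For almost every $E$, the variable $b_o$ almost surely has a finite
limit as $\eta\downarrow0$. If $E\notin\Sigma$, this limit is zero, by
the definition of $\Sigma$ and transitivity. By dominated convergence,
$b$ is small. Since $\im\mathbf G$ is positive, its off-diagonal
entries are small as well. The Schur complement formula gives
\[
\mathbf G^{-1}=\begin{pmatrix}g_1^{-1}&1\\1&g_2^{-1}\end{pmatrix},
\qquad
\begin{pmatrix}s_1&0\\0&s_2\end{pmatrix}
=\mathbf G^{-1}(\im\mathbf G)(\mathbf G^{-1})^*.
\]
Thus $s_j$ is small, and then $m_j$ is small by (\ref{e:ms}). By
(\ref{e:uu}) and the first expressions in (\ref{e:Q}), $Q-\tilde Q$ is
small. The resolvent identity now shows that
\[
tQ(1+t^2Q^*Q)^{-1}-t\tilde Q(1+t^2\tilde Q^*\tilde Q)^{-1}
\]
is small. Its norm is at most $1$, so it tends to zero in
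$L^1(\hat\tau)$. Averaging over the edges at $o$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:key}}~\\
Choose the sign so that $\re(\pm i\Theta(z_0))=|\im\Theta(z_0)|$. For
$1\leq t\leq\sqrt K$ consider
\[
v_t(z)=\av\log\Delta\big(1\pm it\,g_1(z)g_2(z)\big).
\]
This function is subharmonic in $\C_+$ and bounded above in every
half-plane $\im z\geq\eta>0$. By Jensen's inequality and
(\ref{e:upper}),
\begin{equation}\label{e:jensen}
v_t(z_0+i\eta)\leq\int(p_t+q_t)(E+i\eta)\,d\omega(E).
\end{equation}

By (\ref{e:N}) and the assumption $K\geq N^8$, we have
\[
\|t\,g_1(z_0)g_2(z_0)\|\leq tN^2/K\leq1/4.
\]
So near $z_0$ we can compute $v_t$ from the power series of the
logarithm. This shows that $v_t(z_0+i\eta)\to v_t(z_0)$ uniformly in
$t$, and that
\[
v_t(z_0)\geq t\,|\im\Theta(z_0)|-t^2N^4/K^2.
\]
Since $N^4\leq\sqrt K$, it follows that
\begin{equation}\label{e:lower}
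\lim_{\eta\downarrow0}\int_1^{\sqrt K}v_t(z_0+i\eta)\,\frac{dt}{t^2}
\geq\frac{\log K}2\,|\im\Theta(z_0)|-\frac1K\,.
\end{equation}

Now integrate the right-hand side of (\ref{e:jensen}) against
$dt/t^2$ over $[1,\sqrt K]$. By (\ref{e:pq}), the result is at most
\[
7\int D\,d\omega+2\log K\int_\Sigma D\,d\omega
+\int_1^{\sqrt K}\!\int_{\R\setminus\Sigma}q_t\,d\omega\,\frac{dt}{t^2}\,.
\]
The last term tends to zero as $\eta\downarrow0$, by
Proposition~\ref{p:real} and dominated convergence. To the first two
terms we apply the Cauchy--Schwarz inequality and (\ref{e:D}).
Comparing with (\ref{e:lower}), we arrive at
\[
\frac{\log K}2\,|\im\Theta(z_0)|\leq\frac1K+\frac{24\log N}K
\Big(7+2\,\omega(\Sigma)^{1/2}\log K\Big).
\]
Multiplication by $2K/\log K$ gives the stated inequality. \qed

\end{document}
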